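\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\title{A Polynomial Time Membership Algorithm for\\ Finite Algebras with Few Subpowers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}
\newenvironment{proof}{\par\noindent{\it Proof:}\ \ }{\hfill$\Box$\medskip}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\gen}[1]{\langle #1\rangle}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic polynomial time algorithm that decides whether a
tuple lies in the subalgebra of $A_1\times\cdots\times A_n$ generated by
given tuples, provided that the finite algebras $A_j$ have a Mal'cev
operation or, more generally, a $k$-edge operation for a fixed~$k$. The
algebras may be part of the input. In particular, the subpower membership
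problem of every finite algebra with few subpowers is in~P. This answers a
question of Willard and one of Idziak, Markovi\'c, McKenzie, Valeriote and
Willard. The previous general upper bound was~NP.

The proof is a reduction to permutation groups. For a fixed Mal'cev algebra
and $O(n)$ generators, random subproducts and Cooperman's Fibonacci cube
bring the time down to $O(n^3)$. For algebras with a quasigroup operation we
also compute the order of the subalgebra and produce uniformly random
elements of it. Unless $\mathrm{RP}=\mathrm{NP}$, nearly uniform random
generation is infeasible for a certain Mal'cev algebra with three elements.
\end{abstract}

\section{Introduction}

Computation with a group given by generators rests on two tasks, drawing a
random element and testing membership. Cooperman's Fibonacci cube
algorithm~\cite{Coo02} performs the first in $O(\log^2|G|)$ group operations,
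and he derives from it a fast algorithm for the second in permutation
groups. This paper asks how far beyond groups the two tasks remain feasible.

The black box model is of no use for that question, because an extra
operation could act trivially except at one hidden argument. The
appropriate model imitates a permutation group with known orbits. An {\em
algebra} is a finite set with finitely many operations, given by their
tables. Let $A_1,\ldots,A_n$ be algebras of one signature, and let the
operations act coordinatewise on their product. We are given $s\ge1$ tuples in
the product and a further tuple~$z$, and we must decide whether $z$ lies in
the subalgebra $B$ that the $s$ tuples generate. Note that $B$ can have
exponential size. When all the $A_j$ equal one fixed algebra~$A$, one calls
$B$ a {\em subpower} and the problem is the {\em subpower membership problem}
$\mathrm{SMP}(A)$.

For a group $A$, Sims's algorithm puts $\mathrm{SMP}(A)$ in~P. For a general
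algebra the problem can be EXPTIME-complete~\cite{Koz08}. A feature of groups
that Sims's algorithm exploits is that all subgroups of $A^n$ have short
descriptions. An algebra has {\em few subpowers} if $A^n$ has only
$2^{n^{O(1)}}$ subalgebras. Examples are lattices and all algebras with a
{\em Mal'cev} term, that is, a term with $m(x,y,y)=m(y,y,x)=x$. The latter
include groups, rings, modules, loops and quasigroups, with any further
operations adjoined. An algebra has few subpowers if and only if it has a
{\em $k$-edge} term (Definition~\ref{def:edge}) for some~$k$~\cite{BIM10}.
Mal'cev terms are the case $k=2$.

Willard~\cite{Wil07} asked whether $\mathrm{SMP}(A)$ is in P for every
Mal'cev algebra. The same question for all algebras with few subpowers was
posed in~\cite{IMM10}. We answer both affirmatively, and in a stronger form
than they were asked. For each fixed~$k$, membership is decidable in
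deterministic polynomial time even when the algebras are part of the input
(Theorem~\ref{thm:main}). The structural reason is that a tuple outside $B$ is
excluded either by fewer than $k$ of its coordinates or by a permutation group
(Corollary~\ref{cor:separation}).

Random generation behaves differently. It is feasible whenever there is a
quasigroup operation (Theorem~\ref{thm:sample}), but it is NP-hard for some
Mal'cev algebras (Theorem~\ref{thm:hard}). So Cooperman's route, from random
elements to membership, cannot be followed inside~$B$. It can be followed in
an auxiliary group, and this gives our fastest algorithm
(Theorem~\ref{thm:cubic}).

\subsection{Previous work}

Membership in permutation groups was solved by Sims~\cite{Sim71}, with a
polynomial bound due to Furst, Hopcroft and Luks~\cite{FHL80}. Polynomial time
random generation in black box groups is due to Babai~\cite{Bab91}.
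Dixon~\cite{Dix08} gave a simplified analysis of a variant of Cooperman's
algorithm. For spectral bounds on the product replacement algorithm,
see~\cite{KKN21,MM25}. Semigroups are much harder: their subpower membership
problem can be PSPACE-complete~\cite{BKMS16}, and only some classes of them
admit short straight line programs~\cite{STW26}.

Mayr~\cite{May12} showed that $\mathrm{SMP}(A)$ is in NP for Mal'cev algebras.
He put it in P for expansions of nilpotent Mal'cev algebras of prime power
order. Bulatov, Mayr and Szendrei~\cite{BMS19} extended the NP bound to all
algebras with few subpowers, and obtained P when $A$ generates a residually
small variety. Kompatscher~\cite{Kom24} obtained P for a class of 2-nilpotent
algebras. To our knowledge, the question has remained open even for finite
loops.

Several ideas are borrowed. Replacing an exponential set by a few elements
with the same span goes back to Sch\"utzenberger~\cite{Sch61}, and was used
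for identity testing by Raz and Shpilka~\cite{RS05}.
Section~\ref{sec:image} does this with permutation groups in place of vector
spaces. Passing to images of idempotent polynomials is the basic method of
tame congruence theory~\cite{HM88}, although we need none of its theorems.
Lemmas~\ref{lem:edge} and~\ref{lem:fork} are forms of the argument for compact
representations in~\cite{BD06,BIM10}. Connections between Mal'cev operations
and embeddings into possibly infinite groups appear in~\cite{BGJ25}.

\subsection{Outline of contents}

The main result is Theorem~\ref{thm:main}, and its algorithm is in
Section~\ref{sec:code}. Section~\ref{sec:prelim} collects definitions and the
facts about groups that we quote.

Section~\ref{sec:image} applies to arbitrary algebras. If $F$ maps tuples to
permutations, one coordinate at a time, it shows how to compute the group
generated by $F(B)$ without listing~$B$.

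Section~\ref{sec:decomp} is where the edge operation is used. It shows that a
subalgebra either is an orbit of such a group, or can be replaced by one or
two smaller retracts. Section~\ref{sec:algorithm} combines the two sections
into the membership algorithm.

Section~\ref{sec:cubic} gives the Monte Carlo algorithm for a fixed algebra.
Section~\ref{sec:random} treats random generation, and
Section~\ref{sec:terms} gives two applications to term operations.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Permutation groups and random elements}

The first theorem below is the only outside result needed for
Theorem~\ref{thm:main}. The other two statements are used only for the Monte
Carlo algorithm.

\begin{theorem}[\cite{Sim71,FHL80}]
\label{thm:sims}
Given generators of a permutation group, one can do the following in
deterministic polynomial time: find its order, test membership, and find the
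pointwise stabilizer of a set of points. Generating sets can be kept of size
polynomial in the degree. One also obtains a chain of transversals, from which
uniformly random elements can be drawn.
\end{theorem}

A {\em random subproduct} of a list $g_1,\ldots,g_D$ is
$g_1^{e_1}\cdots g_D^{e_D}$, where the $e_i\in\{0,1\}$ are independent and
uniform.

\begin{lemma}[\cite{BCF95}]
\label{lem:subproduct}
A random subproduct of a list generating a group $K$ lies outside any given
proper subgroup of $K$ with probability at least~$1/2$.
\end{lemma}

\begin{theorem}[Fibonacci cube, \cite{Coo02,Dix08}]
\label{thm:cube}
Fix $\eta>0$. Given $D$ generators of a finite group $H$ and a bound
$\ell\ge\log_2|H|$, one can set up a sampler using $O((D+\ell)\ell)$ group
operations. Each independent sample then costs $O(D+\ell)$ group operations.
With probability at least $1-\eta$ over the setup, the sampler gives every
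element probability at least $1/(2|H|)$.
\end{theorem}

\subsection{Products and edge operations}

Write $[n]=\{1,\ldots,n\}$. For $J\subseteq[n]$, the projections of a tuple $x$
and of a set $B$ of tuples are $x_J$ and $B_J$. We count constants of the
signature among the generators, so all operations have positive arity.

A map $h\colon\prod_jS_j\to\prod_jT_j$ is {\em coordinatewise} if
$h(x)=(h_1(x_1),\ldots,h_n(x_n))$ for some maps $h_j$. It is stored as $n$
tables. Coordinatewise operations of several variables are defined in the same
way.

If $|J|$ is bounded, then $B_J$ can be listed in polynomial time by closing
the projected generators under the operations. Carrying the other coordinates
along gives, for each member of $B_J$, a tuple of $B$ that projects to it.

\begin{definition}
\label{def:edge}
Let $k\ge2$. An operation $t$ of arity $k+1$ is a {\em $k$-edge operation} if
\[
 t(y,y,x,x,\ldots,x)=t(y,x,y,x,\ldots,x)=x,
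\]
and if $t$ has value $x$ whenever one argument beyond the third is $y$ and all
the others are~$x$. We put
\[
 p(x,y,z)=t(y,z,x,\ldots,x),\qquad d(x,y)=p(x,x,y)=t(x,y,x,\ldots,x).
\]
\end{definition}

Thus $t(x,\ldots,x)=x$ and $p(x,y,y)=x$. If $m$ is a Mal'cev operation, then
$t(x,y,z)=m(y,x,z)$ is a 2-edge operation, and $d(x,y)=y$.

Let $N\ge2$ bound the sizes of the $A_j$, and put $\omega=N!$. For a
coordinatewise self-map $g$ of a product of sets of size at most~$N$, the power
$g^\omega$ is idempotent. It is the identity exactly when $g$ is a permutation,
and then $g^{-1}=g^{\omega-1}$. These powers are computable in polynomial time
by repeated squaring.

\section{The group generated by the image of a subalgebra}
\label{sec:image}

Let $\Omega_1,\ldots,\Omega_n$ be finite sets, let
$\Sigma=\prod_j\Sym(\Omega_j)$, and fix a subgroup $M\le\Sigma$ given by
generators. For a product $S=\prod_jS_j$ of finite sets, the coordinatewise maps
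$S\to\Sigma$ form a group under pointwise multiplication, namely
\[
 \mathcal F_S=\prod_j\Sym(\Omega_j)^{S_j}.
\]
This is a permutation group on the disjoint union of the sets
$S_j\times\Omega_j$. Its degree is polynomial, although $S$ may be exponentially
large.

\begin{definition}
For $X\subseteq S$, let
\[
 K(X)=\{F\in\mathcal F_S\colon F(X)\subseteq M\},\qquad
 \cl(X)=\{x\in S\colon F(x)\in M\mbox{ for all }F\in K(X)\}.
\]
\end{definition}

Clearly $K(X)$ is a subgroup, and $\cl$ is a closure operator. Moreover
$x\notin\cl(X)$ exactly when $K(X\cup\{x\})$ is a proper subgroup of $K(X)$.

\begin{lemma}
\label{lem:closure}
\begin{enumerate}
\item[(a)] If $h\colon S\to T$ is coordinatewise, then
 $h(\cl X)\subseteq\cl(h(X))$.
\item[(b)] For an explicit list $X$, one can compute $K(X)$ and test membership
 in $\cl(X)$ in polynomial time.
\item[(c)] From an explicit list $Y$, one can select in polynomial time a sublist
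 $X$ with $Y\subseteq\cl(X)$ and $|X|\le\log_2|\mathcal F_S|$. We call $X$ a
 {\em basis} of~$Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) If $F\in K(h(X))$, then $F\circ h\in K(X)$. So $F(h(x))\in M$ for all
$x\in\cl(X)$.

(b) Start from $K(\emptyset)=\mathcal F_S$ and add one tuple $x$ at a time.
Evaluation at $x$ is a homomorphism $K(X)\to\Sigma$. Its kernel is the pointwise
stabilizer of the sets $\{x_j\}\times\Omega_j$, which Theorem~\ref{thm:sims}
finds. The group $K(X\cup\{x\})$ is the preimage of~$M$. The constant maps with
values in $M$ belong to $K(X)$, so this preimage is generated by the kernel and
by the constant maps whose values are the generators of~$M$. Finally,
$x\in\cl(X)$ if and only if every generator $F$ of $K(X)$ has $F(x)\in M$.

(c) Scan $Y$, and keep a tuple only if it is outside the closure of those already
kept. Each tuple kept at least halves~$K$.
\end{proof}

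The constant maps matter in (b). They make it unnecessary to intersect two
permutation groups, for which no polynomial time algorithm is known.

\begin{lemma}
\label{lem:saturate}
Given arbitrary algebras $A_j$ and generators of $B\le\prod_jA_j$, one can find
in polynomial time a list $X\subseteq B$ with $B\subseteq\cl(X)$.
\end{lemma}
\begin{proof}
Let $X$ initially be a basis of the list of generators. For an operation $f$ of
arity~$r$, put $X_1=X$. For $i<r$, let $X_{i+1}$ be a basis of $X_i\times X$,
regarded as a subset of $\prod_jA_j^{i+1}$. The sets $A_j^{i+1}$ are no larger than
the tables of~$f$, so this takes polynomial time.

For fixed $x\in X$, the map $u\mapsto(u,x)$ is coordinatewise. Hence
Lemma~\ref{lem:closure}(a) and induction give $X^i\subseteq\cl(X_i)$. The map
$f\colon\prod_jA_j^r\to\prod_jA_j$ is also coordinatewise, so
\[
 f(X^r)\subseteq\cl(f(X_r)).
\]
If, for some $f$, an element of $f(X_r)$ is outside $\cl(X)$, append it to $X$ and
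repeat. The new element lies in~$B$, and it at least halves $K(X)$. So the process
stops after polynomially many steps. At that point $f(X^r)\subseteq\cl(X)$ for
every~$f$.

We claim that $\cl(X)$ is a subalgebra. We show by induction on $i$ that
$f(y^1,\ldots,y^r)\in\cl(X)$ whenever the first $i$ arguments lie in $\cl(X)$ and
the others in~$X$. The case $i=0$ has just been obtained. For the step from $i-1$
to~$i$, fix all arguments except the $i$-th. This gives a coordinatewise map $h$ with
$h(X)\subseteq\cl(X)$, and Lemma~\ref{lem:closure}(a) yields
$h(\cl X)\subseteq\cl(X)$. This proves the claim. Since $\cl(X)$ contains the
generators, it contains~$B$.
\end{proof}

\begin{theorem}
\label{thm:image}
Given arbitrary algebras $A_j$, generators of $B\le\prod_jA_j$, and a coordinatewise
map $F\colon\prod_jA_j\to\prod_j\Sym(\Omega_j)$, one can compute the group
$\gen{F(B)}$ in deterministic polynomial time.
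\end{theorem}
\begin{proof}
Begin with $M=1$. Find the list $X$ of Lemma~\ref{lem:saturate} for the current~$M$.
If $F(X)\not\subseteq M$, replace $M$ by $\gen{M,F(X)}$ and repeat. This happens at
most $\log_2|\Sigma|$ times, and throughout $M\le\gen{F(B)}$. When $F(X)\subseteq M$,
we have $F\in K(X)$. Since $B\subseteq\cl(X)$, it follows that $F(B)\subseteq M$.
\end{proof}

No compatibility between $F$ and the operations is assumed in this theorem.

\begin{definition}
A coordinatewise map $F$ into a product of symmetric groups {\em separates} $z$
from $B$ if $F(z)\notin\gen{F(B)}$.
\end{definition}

A separating map proves that $z\notin B$, and Theorem~\ref{thm:image} checks the
proof. It remains to find such maps.

\section{Decomposition of a subalgebra}
\label{sec:decomp}

\begin{definition}
A {\em pointed system} $(U,t,W,o)$ consists of a product $U=\prod_{j=1}^nU_j$ of
sets of size at most~$N$, a coordinatewise $k$-edge operation $t$ on~$U$, a subset
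$W\subseteq U$ that is closed under $t$ and projects onto every $U_j$, and a tuple
$o\in W$. Its {\em size} is $\nu(U)=\sum_j(|U_j|-1)$.

A tuple $x\in U$ is {\em locally consistent} if $x_J\in W_J$ whenever $|J|<k$. It is a
{\em neighbor} if, in addition, $x_j=o_j$ for all $j<n$.
\end{definition}

A {\em polynomial} is an operation on $U$ composed from $t$, variables, and
constants in~$W$. Polynomials are coordinatewise. They preserve $W$ and each
projection $W_J$, and hence they preserve local consistency.

Let $\rho$ be an idempotent unary polynomial with $\rho(o)=o$. The {\em retract} by
$\rho$ is $(\rho(U),\rho\circ t,\rho(W),o)$. It is again a pointed system, since
$\rho\circ t$ satisfies the edge identities on $\rho(U)$ and $\rho(W)=W\cap\rho(U)$.
The map $\rho$ sends neighbors to neighbors of the retract.

\subsection{Neighbors}

\begin{lemma}
\label{lem:edge}
Let $b\in W$, and let $x$ be locally consistent with $x_j=b_j$ for all $j<n$. If
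$d(b,x)\in W$, then $x\in W$.
\end{lemma}
\begin{proof}
We prove $x_J\in W_J$ by induction on~$|J|$. If $n\notin J$, the tuple $b$ shows this.
If $|J|<k$, it holds by hypothesis. Otherwise, project everything to~$J$ and choose
distinct $j_2,\ldots,j_k\in J\setminus\{n\}$. By induction there are
$b^2,\ldots,b^k\in W_J$ such that $b^l$ agrees with $x$ outside coordinate~$j_l$.

Consider the following three elements of $W_J$:
\[
 u^0=d(b,b^2),\qquad u^1=d(b,x),\qquad u^2=t(b,b^2,b,b^3,\ldots,b^k).
\]
By the edge identities, each agrees with $x$ outside the coordinates $n$ and~$j_2$.
Put $\alpha=d(b_n,x_n)$ and $\beta=d(x_{j_2},b^2_{j_2})$. In the coordinates $(n,j_2)$,
the three elements are
\[
 (\alpha,\beta),\qquad(\alpha,x_{j_2}),\qquad(x_n,\beta).
\]
It follows that $t(u^0,u^1,u^2,b^3,\ldots,b^k)=x_J$. Indeed, in coordinate $n$ the
arguments have the pattern $(y,y,x,\ldots,x)$, and in coordinate $j_2$ they have the
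pattern $(y,x,y,x,\ldots,x)$. In any other coordinate at most one argument deviates
from~$x$, and it is beyond the third.
\end{proof}

For neighbors $x$ and~$x'$, write $x\sim x'$ if there are $u,v\in W$ that agree in all
coordinates $j<n$ and have $u_n=x_n$ and $v_n=x'_n$. This relation is symmetric. It is
reflexive because $W$ projects onto~$U_n$.

\begin{lemma}
\label{lem:fork}
\begin{enumerate}
\item[(a)] A polynomial $g$ with $g(o,\ldots,o)=o$ maps neighbors to neighbors, and it
 respects~$\sim$ in all arguments simultaneously.
\item[(b)] Let $x\in W$ and $x'$ be neighbors. Then $x'\in W$ if and only if $x\sim x'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The map $g$ preserves local consistency, and it returns $o_j$ in each coordinate
$j<n$. To see that it respects~$\sim$, apply it to the witnesses $u$ and to the
witnesses~$v$.

(b) If $x'\in W$, take $u=x$ and $v=x'$. Conversely, witnesses $u,v$ for $x\sim x'$ give
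$d(x,x')=p(x,u,v)\in W$, and Lemma~\ref{lem:edge} applies.
\end{proof}

\subsection{The three cases}

Let $\pi(x)=d(o,x)$. This is a polynomial fixing~$o$. If $\pi$ is a permutation of~$U$,
define the polynomial
\[
 q(x,y)=\pi^{-1}\bigl(p(o,x,y)\bigr).
\]
For all $y\in U$ it satisfies
\begin{equation}
\label{eq:q}
 q(o,y)=y,\qquad q(y,y)=o.
\end{equation}
For $y\in W$, let $g_y$ be the unary polynomial $x\mapsto q(x,y)$. It interchanges $o$
and~$y$. As $\omega$ is even, $g_y^\omega$ fixes both. Every pointed system is in
exactly one of the following cases.

\paragraph{Case 1: ($\pi$ is not a permutation)} Put $\rho=\pi^\omega$.

\begin{lemma}
\label{lem:case1}
We have $\nu(\rho(U))<\nu(U)$. If $z\notin W$ is a neighbor, then $\rho(z)\notin W$.
\end{lemma}
\begin{proof}
The idempotent $\rho$ is not the identity, so the size drops. By
Lemma~\ref{lem:edge} with $b=o$, the map $\pi$ sends neighbors outside $W$ to
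neighbors outside~$W$. So do its powers.
\end{proof}

\paragraph{Case 2: ($\pi$ is a permutation, and for some $y\in W$ the map $g_y^\omega$
is neither the identity nor constant)} Put
\[
 \rho_1=g_y^\omega,\qquad h(x)=q(\rho_1(x),x),\qquad \rho_2=h^\omega.
\]
All three are polynomials fixing~$o$. In a module, $\rho_1$ and $\rho_2$ would be
complementary projections. The next lemma is what survives of this in general.

\begin{lemma}
\label{lem:case2}
Both $\rho_1(U)$ and $\rho_2(U)$ have smaller size than~$U$, and
\[
 \nu(\rho_1(U))+\nu(\rho_2(U))\le\nu(U).
\]
If $z\notin W$ is a neighbor, then $\rho_1(z)\notin W$ or $\rho_2(z)\notin W$.
\end{lemma}
\begin{proof}
By (\ref{eq:q}) and idempotence, $h(\rho_1(x))=q(\rho_1(x),\rho_1(x))=o$ for all~$x$.
So in each coordinate, $h$ collapses the image of $\rho_1$ to one point. Therefore
\[
 |\rho_2(U)_j|\le|h(U)_j|\le|U_j|-|\rho_1(U)_j|+1.
\]
Summing over $j$ gives the inequality. Since $\rho_1$ is neither the identity nor
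constant, $0<\nu(\rho_1(U))<\nu(U)$. Hence $\nu(\rho_2(U))<\nu(U)$ as well.

Let $Z$ be the set of neighbors $x$ with $x\notin W$ and $\rho_1(x)\in W$. It is enough
to show $h(Z)\subseteq Z$. Take $x\in Z$. Both $\rho_1(x)$ and $o$ are neighbors in~$W$,
so $\rho_1(x)\sim o$. By Lemma~\ref{lem:fork}(a),
\[
 h(x)=q(\rho_1(x),x)\sim q(o,x)=x.
\]
Since $x\notin W$, Lemma~\ref{lem:fork}(b) gives $h(x)\notin W$. Applying $\rho_1$ to the
displayed relation gives $\rho_1(h(x))\sim\rho_1(x)$. Since $\rho_1(x)\in W$, the same
lemma gives $\rho_1(h(x))\in W$. Thus $h(x)\in Z$.
\end{proof}

\paragraph{Case 3: ($\pi$ is a permutation, and for every $y\in W$ the map $g_y^\omega$
is the identity or constant)} For $u\in U_j$, let $F_j(u)$ be the map
$x\mapsto q_j(x,u)$ if that is a permutation of~$U_j$, and the identity otherwise. This
defines a coordinatewise map $F\colon U\to\prod_j\Sym(U_j)$.

\begin{lemma}
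\label{lem:case3}
The map $F$ separates every $z\in U\setminus W$ from~$W$.
\end{lemma}
\begin{proof}
Let $y\in W$. If $g_y^\omega$ is the identity, then $F(y)=g_y$. Otherwise $g_y^\omega$ is
constant. Then $y=o$, because $g_y^\omega$ fixes both. Moreover, $g_y$ fails to be a
permutation in every coordinate with $|U_j|>1$, so $F(y)$ is the identity.

In both situations $F(y)$ maps $W$ onto $W$ and sends $o$ to~$y$. Since $W$ projects onto
each~$U_j$, it follows that $F_j(u)(o_j)=u$ for all $u\in U_j$. Therefore $F(z)$ sends $o$
to $z$ for every $z\in U$. If $z\notin W$, then $F(z)$ does not preserve~$W$, whereas
every element of $\gen{F(W)}$ does.
\end{proof}

\section{The membership algorithm}
\label{sec:algorithm}

\subsection{Algorithm}
\label{sec:code}

The set $W$ of a pointed system is never listed. It is represented by a list
$Y\subseteq W$ with $Y_J=W_J$ for all $|J|\le2$. The list $\rho(Y)$ then represents the
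retract by~$\rho$. We regard a permutation of a subset of $U_j$ as a permutation of $U_j$
that fixes the remaining points.

\begin{tabbing}
\quad\=\quad\=\quad\=\quad\=\kill
{\bf Algorithm Separate}\\
INPUT: A pointed system $(U,t,W,o)$, with $W$ represented by $Y$\\
OUTPUT: A list of coordinatewise maps $U\to\prod_j\Sym(U_j)$\\
\>Determine the case, letting $y$ range over $Y$ only\\
\>Case 1: Return all $F\circ\rho$, for $F$ in Separate(retract by $\rho$)\\
\>Case 2: Return all $F\circ\rho_l$, for $l=1,2$ and $F$ in Separate(retract by $\rho_l$)\\
\>Case 3: Return the map $F$ of Lemma~\ref{lem:case3}\\[2ex]
{\bf Algorithm Membership}\\
INPUT: Algebras $A_j$ with a $k$-edge operation $t$; generators of $B$; a tuple $z$\\
OUTPUT: Whether $z\in B$\\
\>Reject if $z_J\notin B_J$ for some $J$ with $|J|<k$\\
\>Replace each $A_j$ by the projection of $B$ to coordinate $j$\\
\>For $i=2$ to $n$ and for each $a\in A_i$\\
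\>\>Let $U=A_1\times\cdots\times A_i$ and $o=(z_1,\ldots,z_{i-1},a)$\\
\>\>Let $W$ be the subalgebra of $U$ generated by $B_{[i]}$ and $o$\\
\>\>For each $F$ in Separate$(U,t,W,o)$\\
\>\>\>Compute $M=\gen{F(B_{[i]})}$ by Theorem~\ref{thm:image}\\
\>\>\>Reject if $F(z_{[i]})\notin M$\\
\>Accept
\end{tabbing}

\subsection{Overview of proof}

Algorithm Separate passes to retracts until it reaches Case~3, where $W$ is an orbit of
a permutation group. Lemmas~\ref{lem:case1} and~\ref{lem:case2} ensure that a neighbor
outside $W$ stays outside along some branch. The size inequality of
Lemma~\ref{lem:case2} keeps the number of branches polynomial.

To make $z$ a neighbor, we need an element of $B_{[i]}$ that differs from $z_{[i]}$ only
in the last coordinate. We do not know one, so Algorithm Membership tries every
candidate~$o$. A wrong candidate does no harm, because a member of $B$ passes the test
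for any map~$F$ whatever.

\subsection{Proof}

\begin{lemma}
\label{lem:separate}
Algorithm Separate runs in polynomial time. Every neighbor $z\notin W$ is separated from
$W$ by one of the maps it returns.
\end{lemma}
\begin{proof}
If $g_y^\omega$ is neither the identity nor constant, then one coordinate $j$ witnesses
the first fact and one coordinate $j'$ witnesses the second. Both facts depend only on
$(y_j,y_{j'})$. So it suffices to try $y\in Y$, and each call determines its case and
computes its maps and tables in polynomial time.

Let $\nu=\nu(U)$. In the recursion tree, sizes strictly decrease from a node to its
children, and the sizes of the children sum to at most the size of the node. Internal
nodes have positive size. Hence they occur at no more than $\nu$ depths, with at most
$\nu$ at each depth. The tree therefore has at most $2\nu^2+1$ nodes.

The second assertion follows by induction on~$\nu$. Case~3 is Lemma~\ref{lem:case3}. In
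Cases~1 and~2, one of the retractions $\rho$ used has $\rho(z)\notin W$. Then $\rho(z)$ is
a neighbor in the retract, and it is outside $\rho(W)$. By induction, the recursive call
returns an $F$ with $F(\rho(z))\notin\gen{F(\rho(W))}$. This says that $F\circ\rho$
separates $z$ from~$W$.
\end{proof}

\begin{theorem}
\label{thm:main}
Fix $k\ge2$. Let $A_1,\ldots,A_n$ be finite algebras of one signature, given by their
tables, and suppose that a designated operation is a $k$-edge operation in each of them.
Given generators of $B\le\prod_jA_j$ and a tuple~$z$, Algorithm Membership decides whether
$z\in B$. It is deterministic, and its time is polynomial in the length of the whole
input.
\end{theorem}
\begin{proof}
The projections $B_J$ with $|J|<k$, and the lists $Y$ that represent the sets~$W$, are
computed as in Section~\ref{sec:prelim}. The time bound now follows from
Lemma~\ref{lem:separate} and Theorems~\ref{thm:image} and~\ref{thm:sims}.

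If $z\in B$, then $F(z_{[i]})\in F(B_{[i]})$ for every~$F$, so the algorithm accepts.

Suppose that $z\notin B$ and that the first line does not reject. Let $i$ be least with
$z_{[i]}\notin B_{[i]}$. Then $i\ge2$, and some $a\in A_i$ has
$o=(z_1,\ldots,z_{i-1},a)\in B_{[i]}$. For this $i$ and this~$a$, we have $W=B_{[i]}$, and
$z_{[i]}$ is a neighbor outside~$W$. By Lemma~\ref{lem:separate}, one of the maps $F$
separates it from $B_{[i]}$, and the algorithm rejects.
\end{proof}

\begin{corollary}
\label{cor:smp}
If a finite algebra $A$ of finite signature has few subpowers, then $\mathrm{SMP}(A)$ is
in~{\rm P}. In particular, this holds for every such algebra with a Mal'cev term.
\end{corollary}
\begin{proof}
By~\cite{BIM10}, $A$ has a $k$-edge term for some~$k$. Adjoining it as an operation changes
no subpower.
\end{proof}

\begin{corollary}
\label{cor:separation}
Let $B\subseteq\prod_jA_j$ be nonempty and closed under a coordinatewise $k$-edge
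operation, and let $z\notin B$. Then either $z_J\notin B_J$ for some $J$ with $|J|<k$, or
there are maps $F_j\colon A_j\to\Sym(A_j)$ that separate $z$ from~$B$.
\end{corollary}
\begin{proof}
Take the map on which Algorithm Membership rejects, and give it the value~$1$ wherever it
is undefined.
\end{proof}

\section{A cubic Monte Carlo algorithm}
\label{sec:cubic}

For a fixed algebra, one group serves for all the maps $F$ at once, and the recursion is
not needed.

\begin{theorem}
\label{thm:cubic}
Fix an algebra $A$ with a $k$-edge term, and fix $\eta>0$. For $s$ generators in~$A^n$,
the problem $\mathrm{SMP}(A)$ can be solved with error probability at most $\eta$ in time
$O(n^2(n+s)+sn^{k-1})$. For a Mal'cev algebra the time is $O(n^2(n+s))$.
\end{theorem}
\begin{proof}
Assume $|A|\ge2$. Let $\Phi$ be the free group on the set $A$ in the variety of groups
generated by $\Sym(A)$. Concretely, $\Phi$ is generated by the tuples $(F(a))_F$ for
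$a\in A$, where $F$ runs over all maps $A\to\Sym(A)$. It is a finite group that depends
only on~$A$, and we regard $A$ as a subset of it. Every map from $A$ to $\Sym(A)$, or
to~$\Phi$, extends uniquely to a homomorphism on~$\Phi$.

Let $H\le\Phi^n$ be the group generated by the set~$B$. If $z\in H$, then no maps
$F_j\colon A\to\Sym(A)$ separate $z$ from~$B$. So by Corollary~\ref{cor:separation},
\[
 z\in B\quad\Longleftrightarrow\quad z\in H\mbox{ and }z_J\in B_J\mbox{ for all }|J|<k.
\]
The last condition is checked in time $O(sn^{k-1})$. It remains to test membership in~$H$.
A multiplication in $\Phi^n$ takes time $O(n)$, and subgroup chains in $\Phi^n$ have length
$O(n)$.

{\em Generators for $H$.} Extend each operation $f\colon A^r\to A$ to a map
$f^*\colon\Phi^r\to\Phi$, one argument at a time. Having defined $f^*$ on
$\Phi^{i-1}\times A^{r-i+1}$, extend it homomorphically in the $i$-th argument. Thus
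\begin{equation}
\label{eq:hom}
 u\longmapsto f^*(u_1,\ldots,u_{i-1},u,b_{i+1},\ldots,b_r)
\end{equation}
is an endomorphism of $\Phi^n$ whenever $u_1,\ldots,u_{i-1}\in\Phi^n$ and
$b_{i+1},\ldots,b_r\in A^n$. Induction on $i$ shows that $f^*(H^r)\subseteq H$.

We follow the pattern of the normal closure algorithm of~\cite{BCF95}. Keep a list~$L$,
initially the $s$ generators. In one {\em round}, for each operation~$f$, draw independent
random subproducts $u_1,\ldots,u_r$ of~$L$ and form $f^*(u_1,\ldots,u_r)$. Then append these
values to~$L$.

Suppose that $K=\gen{L}$ is a proper subgroup of $H$ at the start of a round. The set
$B\cap K$ contains the generators but is not all of~$B$. So $f(b_1,\ldots,b_r)\notin K$ for
some $f$ and some $b_1,\ldots,b_r\in B\cap K$. Assume that $u_1,\ldots,u_{i-1}$ have been drawn
and that (\ref{eq:hom}) sends $b_i$ outside~$K$, as is the case for $i=1$. The elements of
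$K$ that (\ref{eq:hom}) sends into $K$ then form a proper subgroup of~$K$. By
Lemma~\ref{lem:subproduct}, $u_i$ avoids it with probability at least~$1/2$, and the
assumption then holds at the next index. Hence the round enlarges $K$ with probability at
least~$2^{-r}$.

The expected number of rounds until $K=H$ is therefore $O(n)$. By Markov's inequality, $O(n)$
rounds suffice with probability at least $1-\eta/3$. They use $O(n(n+s))$ multiplications.

{\em Membership in $H$.} This step is random sifting, as in~\cite{CF94,Coo02}. Let $H^{(j)}$
consist of the elements of $H$ that are trivial in the first $j$ coordinates. Keep a partial
transversal $T_j$ of $H^{(j)}$ in $H^{(j-1)}$, initially $\{1\}$ and indexed by coordinate~$j$.
Sifting an element of $H$ costs $O(n)$ multiplications, and either reaches the identity or
supplies a new entry. Exactly $\prod_j|T_j|$ elements reach the identity. While some $T_j$ is
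incomplete, this number is at most $(1-1/|\Phi|)|H|$.

Set up the sampler of Theorem~\ref{thm:cube} with failure probability $\eta/3$. Until the
transversals are complete, each sample supplies a new entry with probability at least
$1/(2|\Phi|)$. There are at most $n|\Phi|$ entries, so $O(n)$ samples complete the transversals
with probability at least $1-\eta/3$. This again uses $O(n(n+s))$ multiplications. One more sift
decides whether $z\in H$.
\end{proof}

\section{Random generation}
\label{sec:random}

A binary operation is a {\em quasigroup operation} if all its left and right multiplications
are permutations. The next theorem therefore covers groups, rings, modules, loops and
quasigroups, with arbitrary further operations.

\begin{theorem}
\label{thm:sample}
Let the algebras $A_j$ be part of the input, and suppose that a designated operation $x\cdot y$
is a quasigroup operation in each of them. Given generators of $B\le\prod_jA_j$, one can compute
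$|B|$ in deterministic polynomial time and draw uniformly random elements of $B$ in expected
polynomial time.
\end{theorem}
\begin{proof}
Let $F_j(u)$ be right multiplication by $u$ on~$A_j$. Compute $M=\gen{F(B)}$ by
Theorem~\ref{thm:image}, and let $o$ be one of the generators of~$B$. The group $M$ preserves~$B$,
and $o\cdot B=B$ because left multiplication by $o$ is injective. So $B$ is the orbit of $o$
under~$M$. The stabilizer $M_o$ is the pointwise stabilizer of the $n$ points~$o_j$, and
$|B|=|M:M_o|$. A uniformly random element of $M$ sends $o$ to a uniformly random element of~$B$.
\end{proof}

A Mal'cev operation alone is not enough.

\begin{theorem}
\label{thm:hard}
There is a Mal'cev algebra $A$ with three elements that has the following property. Suppose that
a randomized polynomial time algorithm, given generators of $B\le A^n$, outputs a tuple whose
distribution is within total variation distance $1/2$ of the uniform distribution on~$B$. Then
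$\mathrm{RP}=\mathrm{NP}$.
\end{theorem}
\begin{proof}
Let $A=\{0,1,2\}$, and map it to $\mathbb F_2$ by $\bar0=0$ and $\bar1=\bar2=1$. Let $m(x,y,z)$ be
$x$ if $y=z$, let it be $z$ if $x=y$, and let it be $\bar x+\bar y+\bar z\in\{0,1\}$ otherwise. This
is a Mal'cev operation, and the bar map is a homomorphism onto $(\mathbb F_2,x+y+z)$.

Given a graph with $v$ vertices, use $R=v+2$ coordinates for each edge. For a vertex~$w$, let $c_w$
be the $0/1$ tuple supported on the edges at~$w$. These tuples span the space $C$ of cuts. As
generators take the zero tuple, all the $c_w$, and one more tuple for each coordinate~$i$. That tuple
is $c_w$, for an endpoint $w$ of the edge of~$i$, with its $i$-th entry changed to~$2$.

The subalgebra $B$ that they generate maps onto~$C$. Let $u,u'$ be the two generators just described
that differ only at~$i$, with $u_i=1$ and $u'_i=2$. If $x_i=1$, then $m(x,u,u')$ is $x$ with its
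$i$-th entry changed to~$2$. If $x_i=2$, then $m(x,u',u)$ reverses this change. So $B$ is the full
preimage of~$C$, and a cut with $e$ edges has $2^{Re}$ preimages.

If the maximum cut has $e^*$ edges, all smaller cuts together have at most
$2^v2^{R(e^*-1)}=2^{Re^*}/4$ preimages. A uniform element of $B$ thus represents a maximum cut with
probability at least $4/5$. The assumed algorithm finds one with probability at least $3/10$, which
puts the NP-complete problem MAX CUT in~RP.
\end{proof}

\section{Term operations}
\label{sec:terms}

Because Theorem~\ref{thm:main} allows the algebra to vary, it also answers questions about a single
algebra given by its tables.

\begin{corollary}
\label{cor:terms}
Fix $k$. Given a finite algebra $A$, the table of a $k$-edge term operation, and a partial operation
$\varphi$ on $A$ listed by its values, one can decide in polynomial time whether some term operation of
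$A$ extends~$\varphi$.
\end{corollary}
\begin{proof}
Let $D\subseteq A^r$ be the domain of~$\varphi$. The restrictions to $D$ of the $r$-ary term operations
form the subalgebra of $A^D$ generated by the $r$ projections. Apply Theorem~\ref{thm:main} with
$z=\varphi$.
\end{proof}

A {\em minority} term satisfies $f(y,x,x)=f(x,y,x)=f(x,x,y)=y$. Kazda, Opr\v sal, Valeriote and
Zhuk~\cite{KOVZ20} showed that the existence of a minority term in a given idempotent algebra is in~NP,
and left its exact complexity open.

\begin{corollary}
One can decide in polynomial time whether a given finite idempotent algebra has a minority term.
\end{corollary}
\begin{proof}
A minority term is a Mal'cev term. It is shown in~\cite{KOVZ20} that, for an idempotent algebra, one can
in polynomial time either construct a Mal'cev term operation or determine that there is none. In the
first event, apply Corollary~\ref{cor:terms} to the partial operation prescribed by the minority
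identities.
\end{proof}

\section{Conclusion}

Membership from generators is polynomial for every finite algebra with few subpowers, and the only
algorithmic tools required are those for permutation groups. Random generation extends to algebras with a
quasigroup operation but, unless $\mathrm{RP}=\mathrm{NP}$, not to all Mal'cev algebras.

Three matters are left open. First, our algorithms decide membership but do not express $z$ by a short
straight line program in the generators. Second, the constant in Theorem~\ref{thm:cubic} depends on
$|\Phi|$ and is far too large for practice, while the deterministic algorithm avoids $\Phi$ at the price of
a higher exponent. Third, Theorems~\ref{thm:sample} and~\ref{thm:hard} do not determine exactly which
Mal'cev algebras admit nearly uniform random generation.

\begin{thebibliography}{KOVZ20}

\bibitem[Bab91]{Bab91}
L.~Babai. Local expansion of vertex-transitive graphs and random generation in finite groups.
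In {\em Proc.\ 23rd ACM STOC}, pages 164--174, 1991.

\bibitem[BCF$^+$95]{BCF95}
L.~Babai, G.~Cooperman, L.~Finkelstein, E.~Luks, and \'A.~Seress. Fast Monte Carlo algorithms for
permutation groups. {\em J.~Comput.\ System Sci.}, 50, 1995.

\bibitem[BD06]{BD06}
A.~Bulatov and V.~Dalmau. A simple algorithm for Mal'tsev constraints. {\em SIAM J.~Comput.}, 36, 2006.

\bibitem[BGJ$^+$25]{BGJ25}
J.~Brakensiek, V.~Guruswami, B.~M.~P. Jansen, V.~Lagerkvist, and M.~Wahlstr\"om. The richness of CSP
non-redundancy. Preprint, 2025.

\bibitem[BIM$^+$10]{BIM10}
J.~Berman, P.~Idziak, P.~Markovi\'c, R.~McKenzie, M.~Valeriote, and R.~Willard. Varieties with few
subalgebras of powers. {\em Trans.\ Amer.\ Math.\ Soc.}, 362, 2010.

\bibitem[BKMS16]{BKMS16}
A.~Bulatov, M.~Kozik, P.~Mayr, and M.~Steindl. The subpower membership problem for semigroups.
{\em Internat.\ J.~Algebra Comput.}, 26, 2016.

\bibitem[BMS19]{BMS19}
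A.~Bulatov, P.~Mayr, and \'A.~Szendrei. The subpower membership problem for finite algebras with cube
terms. {\em Log.\ Methods Comput.\ Sci.}, 15, 2019.

\bibitem[CF94]{CF94}
G.~Cooperman and L.~Finkelstein. A random base change algorithm for permutation groups.
{\em J.~Symbolic Comput.}, 17:513--528, 1994.

\bibitem[Coo02]{Coo02}
G.~Cooperman. Towards a practical, theoretically sound algorithm for random generation in finite groups.
arXiv preprint, 2002.

\bibitem[Dix08]{Dix08}
J.~D. Dixon. Generating random elements in finite groups. {\em Electron.\ J.~Combin.}, 15:R94, 2008.

\bibitem[FHL80]{FHL80}
M.~Furst, J.~Hopcroft, and E.~Luks. Polynomial-time algorithms for permutation groups.
In {\em Proc.\ 21st IEEE FOCS}, 1980.

\bibitem[HM88]{HM88}
D.~Hobby and R.~McKenzie. {\em The Structure of Finite Algebras}. Contemporary Mathematics~76,
Amer.\ Math.\ Soc., 1988.

\bibitem[IMM$^+$10]{IMM10}
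P.~Idziak, P.~Markovi\'c, R.~McKenzie, M.~Valeriote, and R.~Willard. Tractability and learnability arising
from algebras with few subpowers. {\em SIAM J.~Comput.}, 39, 2010.

\bibitem[KKN21]{KKN21}
M.~Kaluba, D.~Kielak, and P.~W. Nowak. On property (T) for $\mathrm{Aut}(F_n)$ and
$\mathrm{SL}_n(\mathbb Z)$. {\em Ann.\ of Math.}, 193, 2021.

\bibitem[Kom24]{Kom24}
M.~Kompatscher. The subpower membership problem of 2-nilpotent algebras. In {\em Proc.\ 41st STACS}, 2024.

\bibitem[KOVZ20]{KOVZ20}
A.~Kazda, J.~Opr\v sal, M.~Valeriote, and D.~Zhuk. Deciding the existence of minority terms.
{\em Canad.\ Math.\ Bull.}, 63, 2020.

\bibitem[Koz08]{Koz08}
M.~Kozik. A finite set of functions with an EXPTIME-complete composition problem.
{\em Theoret.\ Comput.\ Sci.}, 407, 2008.

\bibitem[May12]{May12}
P.~Mayr. The subpower membership problem for Mal'cev algebras. {\em Internat.\ J.~Algebra Comput.}, 22, 2012.

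\bibitem[MM25]{MM25}
M.~Marcinkowski and P.~Mizerka. Sampling elements of a finite group: efficiency of the product replacement
algorithm with an accumulator. arXiv:2512.18302, 2025.

\bibitem[RS05]{RS05}
R.~Raz and A.~Shpilka. Deterministic polynomial identity testing in non-commutative models.
{\em Comput.\ Complexity}, 14, 2005.

\bibitem[Sch61]{Sch61}
M.~P. Sch\"utzenberger. On the definition of a family of automata. {\em Information and Control}, 4, 1961.

\bibitem[Sim71]{Sim71}
C.~C. Sims. Computation with permutation groups. In {\em Proc.\ Second Symposium on Symbolic and Algebraic
Manipulation}, pages 23--28, 1971.

\bibitem[STW26]{STW26}
F.~Stober, A.~Thumm, and A.~Wei\ss. Efficient compression in semigroups. arXiv:2601.04747, 2026.

\bibitem[Wil07]{Wil07}
R.~Willard. Four unsolved problems in congruence permutable varieties. Lecture at the Conference on Order,
Algebra, and Logics, Nashville, 2007.

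\end{thebibliography}
\end{document}
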